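\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\codim}{codim}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fa}{\mathfrak a}
\newcommand{\HH}{\mathrm H}

\begin{document}

\title{Noetherian Enveloping Algebras and Homological Integrals}
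\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field of characteristic two, the enveloping algebra of a Lie
algebra is noetherian only if the Lie algebra is finite dimensional.
It follows that, in characteristic two, every noetherian Hopf algebra
generated by primitive elements is Artin-Schelter Gorenstein. Over an
arbitrary field, an amenable Lie algebra is finite dimensional as soon
as its enveloping algebra has a homological integral or finite global
dimension.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $\fg$ be a Lie algebra over a field $k$ and let $U=U(\fg)$ be its
enveloping algebra. Consider the following conditions.

\smallskip
(FIN) $\fg$ is finite dimensional.

(NOE) $U$ is noetherian.

(GLD) $U$ has finite global dimension.

(INT) $\Ext^i_U(k,U)\neq 0$ for some $i$.
\smallskip

\noindent
Classically, (FIN) implies the other three. The question whether (NOE)
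implies (FIN) goes back to Amayo and Stewart \cite{AS}, and Sierra and
Walton conjectured that it does \cite{SW}. The known cases concern Lie
algebras with additional structure. They include the Witt algebra
\cite{SW}, Krichever-Novikov algebras \cite{Bu} and simple graded Lie
algebras \cite{AM}. See \cite{Ma} for further work, and \cite{ST} for
positive characteristic. To our knowledge the question has not been
answered over any field. Our first theorem answers it in
characteristic two.

\begin{theorem}
\label{thm0.1}
Suppose $\operatorname{char}k=2$. Then $U(\fg)$ is noetherian if and
only if $\fg$ is finite dimensional.
\end{theorem}

Theorem \ref{thm0.1} comes from an inequality that holds for every Lie
algebra of positive characteristic. Here $S^j\fg$ is the $j$th
symmetric power of the adjoint module, and dimensions take values in
$\mathbb N\cup\{\infty\}$.

\begin{theorem}
\label{thm0.2}
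If $\operatorname{char}k=p>0$, then
$$\dim\fg\;\leq\;\sum_{r=1}^{p}\dim \HH_{2r-1}(\fg,S^{p-r}\fg).$$
In particular $\dim\fg\leq\dim\HH_1(\fg,\fg)+\dim\HH_3(\fg,k)$ when
$p=2$.
\end{theorem}

The proof uses the homological form of Cartan's Weil algebra
\cite{Ca}. Its transgression, which in the lowest case is Koszul's map
from invariant forms to third cohomology \cite{Ko}, is classical. We
apply it to $p$th powers.

A Hopf algebra $H$ is \emph{Artin-Schelter Gorenstein}
(AS-Gorenstein) if, on each side, it has finite injective dimension $d$
and $\Ext^*_H(k,H)$ is one-dimensional and concentrated in degree $d$.
Lu, Wu and Zhang \cite{LWZ} called $\Ext^d_H(k,H)$ the
\emph{homological integral} of $H$, and they expected every noetherian
Hopf algebra to have one. This expectation, which originates in a
question of Brown and Goodearl \cite{BG}, is known as the Brown-Goodearl
conjecture. It holds for affine noetherian PI Hopf algebras \cite{WZ}.
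Its present state is surveyed in \cite{Br}, where the cocommutative case
is recorded only under finiteness assumptions on the primitive and
group-like elements.

\begin{corollary}
\label{cor0.3}
Suppose $\operatorname{char}k=2$. Let $H$ be a noetherian Hopf algebra
generated by primitive elements. Then $H$ is a quotient of the
enveloping algebra of a finite dimensional Lie algebra. Hence $H$ is
finite over its affine center, and it is AS-Gorenstein,
Auslander-Gorenstein and Cohen-Macaulay.
\end{corollary}

The second half of the paper treats (INT) and (GLD) in all
characteristics. It is remarked in \cite[Section 1]{LWZ} that $U(\fg)$
has no homological integral when $\fg$ is infinite dimensional. This
needs a hypothesis [Example \ref{ex5.2}]. We call $U$ \emph{stably Ore}
if $D\otimes U$ is an Ore domain for every division $k$-algebra $D$.
This holds if $U$ is amenable, and in particular if $\fg$ has
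subexponential growth. It also holds if all the rings $D\otimes U$ are
noetherian [Lemma \ref{lem3.1}].

\begin{theorem}
\label{thm0.4}
Let $k$ be any field and suppose that $U(\fg)$ is stably Ore. Then
\textup{(FIN)}, \textup{(GLD)} and \textup{(INT)} are equivalent.
\end{theorem}

No grading or finite generation is assumed in Theorem \ref{thm0.4}. The
closest earlier results concern positively graded Lie algebras of finite
type, for which the graded form of (INT) is called finite depth. Finite
depth forces the radical to be finite dimensional \cite{FHJLT}, and
(GLD) forces finite dimension or exponential growth \cite{FHT}. The
corresponding problem for amenable groups is studied in \cite{De}. Our
proof rests on flat homomorphisms from $U$ to polynomial rings over
division rings, which serve as generic linear sections of $\fg^*$.

\begin{theorem}
\label{thm0.5}
Suppose that $U(\fg)$ is noetherian, and that either
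$\operatorname{char}k>0$ or $U(\fg)$ is stably Ore. Then $U(\fg)$ is
AS-Gorenstein if and only if $\fg$ is finite dimensional.
\end{theorem}

Thus in every positive characteristic the Brown-Goodearl conjecture for
enveloping algebras is equivalent to the Sierra-Walton conjecture. We
also show that a noetherian stably Ore enveloping algebra satisfies the
Auslander condition [Theorem \ref{thm4.3}]. We do not prove either
conjecture when $\operatorname{char}k\neq2$. Section 5 states what is
missing from our arguments.

\section{A Homological Bound on the Dimension}

Modules are left modules unless we say otherwise, and $\otimes$ means
$\otimes_k$. We write $\{U_n\}$ for the PBW filtration of $U$ and
$S=S(\fg)$ for $\gr U$. The antipode identifies $U$ with its opposite
ring, so the noetherian and Ore conditions on $U$ are left-right
symmetric.

For a $U$-module $M$, the space $\HH_i(\fg,M)=\Tor^U_i(k,M)$ is the
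homology of the complex $\Lambda^\bullet\fg\otimes M$ with differential
\begin{equation}
\label{E1.0.1}
\partial(\omega\otimes m)=\sum_a(-1)^a\omega_a\otimes y_am
+\sum_{a<b}(-1)^{a+b}[y_a,y_b]\wedge\omega_{ab}\otimes m .
\tag{E1.0.1}
\end{equation}
Here $\omega=y_1\wedge\dots\wedge y_i$, and $\omega_a$, $\omega_{ab}$
are obtained from $\omega$ by omitting the indicated factors.

Both sides of Theorem \ref{thm0.2} are unchanged by a field extension.
So in this section we assume that $k$ is algebraically closed.

Let $\Gamma^j\subset\fg^{\otimes j}$ be the submodule of tensors fixed
by the symmetric group. Since $k$ is infinite, $\Gamma^j$ is spanned by
the tensors $x^{\otimes j}$ with $x\in\fg$. Put
$W_{i,j}=\Lambda^i\fg\otimes\Gamma^j$. Using the inclusion
$\Gamma^j\subset\fg\otimes\Gamma^{j-1}$, write $m\in\Gamma^j$ as
$\sum m'\otimes m''$ and define
$$\kappa:W_{i,j}\to W_{i+1,j-1},\qquad
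\kappa(\omega\otimes m)=\sum m'\wedge\omega\otimes m''.$$
For $j=0$ we set $\kappa=0$.

\begin{lemma}
\label{lem1.1}
Give $W_{i,j}$ the degree $i+2j$ and let $W=\bigoplus W_{i,j}$.
\begin{enumerate}
\item[(a)] $\kappa^2=0$ and $\partial\kappa+\kappa\partial=0$.
\item[(b)] The complex $(W,\partial+\kappa)$ has no homology in positive
degrees.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $j\geq1$, and it is enough to evaluate on
$\omega\otimes m$ with $m=x^{\otimes j}$. The first identity follows
from $x\wedge x=0$. For the second put $n=x^{\otimes(j-1)}$. Then
$xn=0$, and $ym=[y,x]\otimes n+x\otimes yn$ for $y\in\fg$. By
\eqref{E1.0.1},
\begin{align*}
\partial\kappa(\omega\otimes m)
&=-\omega\otimes xn-\sum_a(-1)^a x\wedge\omega_a\otimes y_an
  +\sum_a(-1)^a[x,y_a]\wedge\omega_a\otimes n\\
&\qquad+\sum_{a<b}(-1)^{a+b}[y_a,y_b]\wedge x\wedge\omega_{ab}\otimes n,\\
\kappa\partial(\omega\otimes m)
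&=\sum_a(-1)^a x\wedge\omega_a\otimes y_an
  +\sum_a(-1)^a[y_a,x]\wedge\omega_a\otimes n\\
&\qquad+\sum_{a<b}(-1)^{a+b}x\wedge[y_a,y_b]\wedge\omega_{ab}\otimes n.
\end{align*}
The sum is $-\omega\otimes xn=0$.

(b) The map $\kappa$ preserves $i+j$. For $i+j=s>0$ it gives the complex
$$0\to\Gamma^s\to\Lambda^1\fg\otimes\Gamma^{s-1}\to\dots\to
\Lambda^s\fg\to0,$$
which depends only on the vector space $\fg$. For a finite dimensional
vector space this is the dual of the degree $s$ part of the Koszul
resolution of $k$ over a polynomial ring. It is therefore exact in every
characteristic. By passing to a direct limit it is exact in general.
Hence the homology of $(W,\kappa)$ is $W_{0,0}=k$. Each degree of $W$
contains only finitely many $W_{i,j}$, so the spectral sequence of the
double complex gives the assertion.
\end{proof}

\begin{proposition}
\label{prop1.2}
For every $s\geq1$,
$$\dim\HH_0(\fg,\Gamma^s)\leq
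\sum_{r=1}^s\dim\HH_{2r-1}(\fg,\Gamma^{s-r}).$$
\end{proposition}

\begin{proof}
Filter $W$ by the index $j$. The resulting spectral sequence has
$$E^1_{i,j}=\HH_i(\fg,\Gamma^j),\qquad
d^r:E^r_{i,j}\to E^r_{i+2r-1,\,j-r}.$$
No nonzero differential arrives at $(0,s)$, because its source would
have negative first index. So $E^{r+1}_{0,s}$ is the kernel of
$d^r:E^r_{0,s}\to E^r_{2r-1,s-r}$. The target is a subquotient of
$\HH_{2r-1}(\fg,\Gamma^{s-r})$, and it is zero for $r>s$. Finally
$E^\infty_{0,s}=0$ by Lemma \ref{lem1.1}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.2}]
Consider the module map $\Gamma^j\subset\fg^{\otimes j}\to S^j\fg$. For
$j<p$ it is an isomorphism. For $j=p$ its image is the span of the
elements $x^p$ with $x\in\fg$. This image has the same dimension as
$\fg$. It is a trivial module, because
$y\cdot x^p=p\,x^{p-1}[y,x]=0$. Therefore
$\dim\fg\leq\dim\HH_0(\fg,\Gamma^p)$. Now apply Proposition
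\ref{prop1.2} with $s=p$.
\end{proof}

\section{Noetherian Hopf Algebras in Positive Characteristic}

The field $k$ is no longer assumed to be algebraically closed. We begin
with a standard observation.

\begin{lemma}
\label{lem2.1}
Suppose $U$ is noetherian.
\begin{enumerate}
\item[(a)] $\fg$ is finitely generated as a Lie algebra and as a
$U$-module.
\item[(b)] $\HH_i(\fg,M)$ is finite dimensional for all $i$ and all
finitely generated $U$-modules $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the PBW theorem, $U\fh\cap\fg=\fh$ for every subalgebra $\fh$. So
$\fg$ has the ascending chain condition on subalgebras and is finitely
generated. Lie algebra generators of $\fg$ also generate the adjoint
module.

(b) Apply $k\otimes_U-$ to a resolution of $M$ by finitely generated
free modules.
\end{proof}

\begin{theorem}
\label{thm2.2}
Suppose that $\operatorname{char}k=p>0$ and that $U$ is noetherian. If
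$S^j\fg$ is a finitely generated $U$-module for $2\leq j\leq p-1$, then
$\fg$ is finite dimensional.
\end{theorem}

\begin{proof}
The modules $S^0\fg=k$ and $S^1\fg=\fg$ are finitely generated too. By
Lemma \ref{lem2.1} every term on the right of Theorem \ref{thm0.2} is
finite.
\end{proof}

For $p=2$ the condition on symmetric powers is empty, so Theorem
\ref{thm0.1} is proved. Reduction modulo $2$ gives the integral form of
the conjecture.

\begin{corollary}
\label{cor2.3}
Let $\fg$ be a Lie ring that is free as an abelian group. Its enveloping
ring over $\mathbb Z$ is noetherian if and only if $\fg$ has finite
rank.
\end{corollary}

\begin{proof}
The enveloping algebra of $\fg/2\fg$ over $\mathbb F_2$ is a quotient of
this ring, so necessity follows from Theorem \ref{thm0.1}. Sufficiency
follows from the PBW theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor0.3}]
Let $\mathfrak l$ be the restricted Lie algebra of primitive elements of
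$H$. Then $H$ is the restricted enveloping algebra $u(\mathfrak l)$
\cite[Lemma 5.3.3 and Proposition 5.5.3]{Mo}. The argument of Lemma
\ref{lem2.1}(a) shows that $\mathfrak l$ has a finite set of generators
as a restricted Lie algebra. Let $\fg$ be the ordinary Lie subalgebra
that they generate. Then $U=U(\fg)$ maps onto $H$, and $\fg$ is a
finitely generated submodule of $H$ under the adjoint action. Hence
\begin{equation}
\label{E2.3.1}
\dim\Tor^H_i(k,M)<\infty\quad\text{for all $i$, where $M=k$ or $M=\fg$.}
\tag{E2.3.1}
\end{equation}
We deduce from \eqref{E2.3.1} that $\dim\fg<\infty$. Since
\eqref{E2.3.1} survives field extension, we may assume that $k$ is
algebraically closed.

Write $U=u(\widehat\fg)$, where $\widehat\fg$ is spanned by the $2^n$th
powers, $n\geq0$, of the elements of a basis of $\fg$. Let $Z$ be the
kernel of the surjection $\widehat\fg\to\mathfrak l$, so that $H=U/UZ$.
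We have $[Z,\fg]\subset Z\cap\fg=0$. Thus $Z$ is central in $U$.

Put $Z_n=Z\cap U_{2^n}$, and note that $Z_0=0$. Since $\gr U$ is a
domain, squaring induces injective semilinear maps
$Z_n/Z_{n-1}\to Z_{n+1}/Z_n$ for $n\geq1$. Let $X\subset Z$ consist of a
basis of $Z_1$ and lifts of bases of the cokernels of these maps. Then
$\{z^{2^n}\mid z\in X,\ n\geq0\}$ is a basis of $Z$. By the restricted
PBW theorem, $u(Z)$ is the polynomial ring $k[X]$ and $U$ is free over
it.

Consequently the Koszul complex $U\otimes\Lambda^\bullet(kX)$ is a
resolution of $H$ by $U$-bimodules that are free on the left. It shows
that $\Tor^U_j(k,H)=\Lambda^j(kX)$, with trivial right $H$-action. For
an $H$-module $M$, change of rings gives
$$E^2_{i,j}=\Tor^H_i(k,M)\otimes\Lambda^j(kX)\ \Longrightarrow\
\HH_{i+j}(\fg,M).$$
For $M=k$ we get an exact sequence
$\Tor_2^H(k,k)\to kX\to\HH_1(\fg,k)$. Its outer terms are finite
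dimensional, so $X$ is finite. By \eqref{E2.3.1} the spectral sequence
now shows that $\HH_1(\fg,\fg)$ and $\HH_3(\fg,k)$ are finite
dimensional. Theorem \ref{thm0.2} gives $\dim\fg<\infty$.

Return to the original field. Since $\dim\fg<\infty$ and the
characteristic is positive, $U$ is finite over an affine central
subalgebra. The same is then true of $H$. So $H$ is an affine noetherian
PI Hopf algebra. Every such Hopf algebra is AS-Gorenstein,
Auslander-Gorenstein and Cohen-Macaulay
\cite[Theorems 0.1 and 0.2]{WZ}.
\end{proof}

The next proposition is the positive characteristic part of Theorem
\ref{thm0.5}.

\begin{proposition}
\label{prop2.4}
Suppose $\operatorname{char}k=p>0$. If $U$ is noetherian and
AS-Gorenstein, then $\fg$ is finite dimensional.
\end{proposition}

\begin{proof}
The functor $\mathbb D=\RHom(-,U)$ is a duality between the bounded
derived categories of finitely generated left and right $U$-modules. By
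Lemma \ref{lem2.1}(a) it applies to $\fg$, and so
$$\Ext^1_U(k,\fg)\cong\Hom(\mathbb D\fg,\mathbb Dk[1]).$$
Here $\mathbb Dk$ is a shift of the homological integral, which is
one-dimensional. The complex $\mathbb D\fg$ has a bounded above
resolution by finitely generated free modules. Hence $\Ext^1_U(k,\fg)$,
the space of outer derivations of $\fg$, has some finite dimension $n$.

Suppose that $\fg$ is infinite dimensional. Choose pairwise disjoint
subsets $I_1,I_2,\dots$ of a basis of $\fg$, each with $n+1$ elements.
The derivations $(\ad x)^p=\ad(x^p)$, for $x\in I_j$, are linearly
dependent modulo inner derivations. So $U$ has central elements
$$z_j=\sum_{x\in I_j}\alpha_xx^p-y_j,\qquad y_j\in\fg,$$
where not all of the scalars $\alpha_x$, $x\in I_j$, vanish.

The symbols of the $z_j$ involve disjoint sets of variables, and each is
monic, up to a scalar, in one of its variables. So they are
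algebraically independent, and $S$ is a graded free module over the
algebra they generate. It follows that $U$ is free over the polynomial
ring $k[z_1,z_2,\dots]$. This is impossible for a noetherian $U$.
\end{proof}

\section{Generic Linear Sections}

In this section and the next, $k$ is arbitrary. Following \cite{El}, we
call $U$, or $\fg$, \emph{amenable} if the following holds. For every
finite dimensional subspace $V\subset U$ and every $\varepsilon>0$ there
is a nonzero finite dimensional subspace $E\subset U$ with
$\dim(E+EV)\leq(1+\varepsilon)\dim E$.

Suppose that the finitely generated subalgebras of $\fg$ have
subexponential growth. Then so do their enveloping algebras \cite{Sm}.
In that case $U$ is amenable, since one can take for $E$ a suitable
power of $k+V$.

\begin{lemma}
\label{lem3.1}
\begin{enumerate}
\item[(a)] If $U$ is amenable, then it is stably Ore.
\item[(b)] If $D\otimes U$ is noetherian for every division algebra $D$,
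then $U$ is stably Ore.
\item[(c)] If $U$ is stably Ore, then so is $U(\fh)$ for every
subalgebra $\fh\subset\fg$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the PBW theorem $D\otimes U$ is a domain, and this gives (b). The
ring $D\otimes U$ is free over $D\otimes U(\fh)$, and this gives (c).

Part (a) is Tamari's counting argument. Let $a,b\in D\otimes V$ be
nonzero, and choose $E$ with $\dim EV<2\dim E$. The left $D$-linear map
$(D\otimes E)^2\to D\otimes EV$ given by $(u,v)\mapsto ua+vb$ has a
nonzero kernel. So the left Ore condition holds. The right one follows
by using $D^{\sf op}$ and the antipode.
\end{proof}

\begin{lemma}
\label{lem3.2}
Suppose $U$ is stably Ore. Let $N$ be a $\fg$-module, regarded as an
abelian Lie algebra. Then $B=U(N\rtimes\fg)$ is an Ore domain.
\end{lemma}

\begin{proof}
By Cohn's theorem \cite{Co}, every enveloping algebra embeds in a
division algebra. Fix such an embedding $B\subset D$. The rules
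$n\mapsto n\otimes1$ for $n\in N$, and
$x\mapsto x\otimes1+1\otimes x$ for $x\in\fg$, define an algebra map
$\iota:B\to D\otimes U$.

Let $A=S(N)\subset B$. The ordered monomials $x^\mu$ in a basis of $\fg$
form a left $A$-basis of $B$. The element $\iota(x^\mu)$ is
$1\otimes x^\mu$ plus terms of lower PBW degree in the second factor. So
the $\iota(x^\mu)$ form a left $D$-basis of $D\otimes U$. Therefore
$D\otimes_AB\cong D\otimes U$ as right $B$-modules.

Suppose that $a,b\in B$ are nonzero and $Ba\cap Bb=0$. Then
$(u,v)\mapsto ua+vb$ is an injective left $A$-linear map $B^2\to B$. The
right $A$-module $D$ is flat, being a vector space over the fraction
field of $A$. Hence $(u,v)\mapsto u\iota(a)+v\iota(b)$ is injective on
$(D\otimes U)^2$. This contradicts the Ore condition for $D\otimes U$.
\end{proof}

\begin{convention}
\label{con3.3}
For the rest of this section $U$ is stably Ore and $c\geq1$ is a fixed
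integer.
\begin{enumerate}
\item[(a)] Let $N$ be the free $U$-module on $v_1,\dots,v_c$. For
$x\in\fg$ put $x^{(i)}=xv_i\in N$. Let $L$ be the division ring of
fractions of $B=U(N\rtimes\fg)$.
\item[(b)] Let $R=L[t_1,\dots,t_c]$, with central variables $t_i$, and
let $R_{(i)}=R[t_i^{-1}]$. We grade and filter $R$ by the total degree
in the $t_i$, and we identify $\gr R$ with $R$.
\item[(c)] Define algebra maps $\phi:U\to R$ and $\lambda:S\to R$ on
$x\in\fg$ by
$$\phi(x)=x+\sum_it_ix^{(i)},\qquad\lambda(x)=\sum_it_ix^{(i)}.$$
\end{enumerate}
\end{convention}

The formula for $\phi$ is that of the Magnus-Shmel'kin embedding into a
wreath product, with the parameters $t_i$ inserted. The map $\lambda$
restricts polynomial functions on $\fg^*$ along a generic linear map
from $c$-space.

\begin{lemma}
\label{lem3.4}
\begin{enumerate}
\item[(a)] $\phi$ is a well-defined filtered homomorphism with
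$\gr\phi=\lambda$. It makes $R$ a flat $U$-module on both sides.
\item[(b)] $\lambda$ makes each $R_{(i)}$ a flat $S$-module on both
sides.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each map $x\mapsto x^{(i)}$ is a $1$-cocycle of $\fg$ with values in
$N$. So $x\mapsto x+\sum t_ix^{(i)}$, together with the identity on $N$,
defines a $k[t_1,\dots,t_c]$-algebra automorphism of
$B[t_1,\dots,t_c]$. The map $\phi$ is the composite of three flat maps:
the free extension $U\subset B[t_1,\dots,t_c]$, this automorphism, and
the Ore localization at $B\setminus\{0\}$. The formula for $\gr\phi$ is
clear.

(b) Let $\{x_\alpha\}$ be a basis of $\fg$. The elements
$x^{(j)}_\alpha$ commute and are algebraically independent. Let
$K\subset L$ be the field they generate. The ring
$k[x_\alpha^{(j)},t_j][t_i^{-1}]$ is a polynomial ring over
$k[t_1,\dots,t_c][t_i^{-1}]$ in the $\lambda(x_\alpha)$ and the
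$x_\alpha^{(j)}$ with $j\neq i$. So it is free over $S$. The ring
$K[t_1,\dots,t_c][t_i^{-1}]$ is a localization of it, and $R_{(i)}$ is
free over this localization.
\end{proof}

\begin{definition}
\label{def3.5}
A graded $S$-module $X$ is \emph{negligible} if $R_{(i)}\otimes_SX=0$
for $i=1,\dots,c$. If $X$ is nonzero and finitely generated, we put
$$\codim X=\sup_{\fv}\ \operatorname{ht}\,(\ann X\cap S(\fv)),$$
where $\fv$ runs over the finite dimensional subspaces of $\fg$. We put
$\codim0=\infty$.
\end{definition}

By Lemma \ref{lem3.4}(b), subquotients of negligible modules are
negligible. A finitely generated $X$ is negligible if and only if
$\dim_L(R\otimes_SX)<\infty$. Note also that $\codim k=\dim\fg$.

\begin{lemma}
\label{lem3.6}
Let $X$ be a finitely generated graded $S$-module. Then $X$ is
negligible if and only if $\codim X\geq c$. In that case
$\Ext^i_S(X,S)=0$ for $i<c$.
\end{lemma}

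\begin{proof}
Assume $X\neq0$ and let $\fa=\ann X$. With $K$ as above, put
$T=K[t_1,\dots,t_c]$. Since $R$ is free over $T$, the module $X$ is
negligible exactly when $\lambda(\fa)$ has no zero in $\bar K^c$ other
than the origin. As $T$ is noetherian, this happens if and only if it
happens for $\lambda(\fa\cap S(\fv))$, for some $\fv$.

Let $C\subset\fv^*\otimes\bar K$ be the cone defined by
$\fa\cap S(\fv)$, and let $e$ be its codimension. On $S(\fv)$, the map
$\lambda$ is the pullback along a linear map
$\ell:\bar K^c\to\fv^*\otimes\bar K$ whose matrix entries are
algebraically independent over $k$. If $e<c$, then $\ell^{-1}(C)$ has
dimension at least $c-e>0$. Now suppose $e\geq c$. The pairs
$(\ell',[t])$, with $\ell'$ linear, $[t]\in\mathbb P^{c-1}$ and
$\ell'(t)\in C$, form a variety of dimension
$c\dim\fv+(c-1)-e<c\dim\fv$. Its projection is a proper closed set of
linear maps, defined over $\bar k$, and so it misses $\ell$. Thus
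$\ell^{-1}(C)=\{0\}$. This proves the equivalence.

If $\codim X\geq c$, then some $\fa\cap S(\fv)$ contains a regular
sequence of length $c$. This sequence is regular on $S$ and annihilates
$X$, which gives the vanishing of $\Ext$.
\end{proof}

A \emph{finite filtered free module} is a free $U$-module $F$ with a
finite basis, an integer degree for each basis element, and the
resulting filtration. Submodules and quotients carry the induced
filtrations. We filter $F_R=R\otimes_UF$ in the same way, so that
$\gr F_R=R\otimes_S\gr F$.

For a submodule $Z\subset F$, we write $RZ$ for the image of
$R\otimes_UZ$ in $F_R$. For a graded submodule $Y\subset\gr F$, we
define $RY\subset\gr F_R$ similarly. For graded submodules of $\gr F_R$,
the notation $Y\sim Y'$ means that they agree in all large degrees.

\begin{lemma}
\label{lem3.7}
Let $Z$ be a submodule of a finite filtered free module $F$. Then
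$R\gr Z\sim\gr(RZ)$.
\end{lemma}

\begin{proof}
Let $M=F/Z$. Let $\widetilde U$, $\widetilde R$ and $\widetilde M$ be
the Rees algebras and the Rees module, with homogenizing element $z$.
The algebra $\widetilde R$ is a polynomial ring in $c+1$ variables over
$L$. So $Y=\widetilde R\otimes_{\widetilde U}\widetilde M$ is a
noetherian graded module. We have
$$Y/zY=R\otimes_S\gr M,\qquad Y/(z-1)Y=R\otimes_UM.$$

Apply $\widetilde R\otimes_{\widetilde U}-$ to the exact sequence
$0\to\widetilde M\xrightarrow{z}\widetilde M\to\gr M\to0$. It shows that
the kernel of $z$ on $Y$ is a quotient of
$$\Tor_1^{\widetilde U}(\widetilde R,\gr M)\cong\Tor^S_1(R,\gr M).$$
The isomorphism holds because $z$ is a central non-zero-divisor in both
Rees algebras. By Lemma \ref{lem3.4}(b), this $\Tor$ module vanishes
when any $t_i$ is inverted. So the kernel of $z$ on $Y$, being finitely
generated, is finite dimensional over $L$. Since $Y$ is noetherian, the
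whole $z$-torsion submodule $Y'\subset Y$ is finite dimensional over
$L$.

The module $Y/Y'$ is the Rees module of $R\otimes_UM=F_R/RZ$. So the
natural surjection
$$\gr F_R/R\gr Z=Y/zY\ \longrightarrow\
\gr(F_R/RZ)=\gr F_R/\gr(RZ)$$
has as its kernel the image of $Y'$. This kernel is zero in large
degrees.
\end{proof}

The next proposition says that syzygies of symbols lift to $U$ up to a
negligible error. It replaces the noetherian property of $S$.

\begin{proposition}
\label{prop3.8}
Let $d:F\to F'$ be a filtered map of finite filtered free modules, and
let $\sigma=\gr d$. If $\gr(\im d)/\im\sigma$ is negligible, then
$\ker\sigma/\gr(\ker d)$ is negligible.
\end{proposition}

\begin{proof}
Let $d_R=R\otimes_Ud$ and $\sigma_R=\gr d_R=R\otimes_S\sigma$. By Lemma
\ref{lem3.7} and the hypothesis,
$$\gr(\im d_R)\sim R\gr(\im d)\sim R\im\sigma=\im\sigma_R.$$
Choose $n_0$ such that the two ends agree in degrees greater than $n_0$.
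The elements of $\im d_R$ of degree at most $n_0$ form a finite
dimensional $L$-space. So there is $n_1\geq n_0$ such that all of them
have preimages of degree at most $n_1$.

Let $\bar u\in\ker\sigma_R$ be homogeneous of degree $n>n_1$, and lift
it to $u\in F_R$. Then $d_Ru$ has degree less than $n$. As long as this
degree exceeds $n_0$, the symbol of $d_Ru$ lies in $\im\sigma_R$. We can
then lower the degree of $d_Ru$ by subtracting from $u$ an element of
degree less than $n$. Once the degree of $d_Ru$ is at most $n_0$, a last
correction of degree at most $n_1$ makes $d_Ru$ zero. These corrections
do not change the symbol of $u$. Hence $\ker\sigma_R\sim\gr(\ker d_R)$.

By Lemma \ref{lem3.4}(a), $\ker d_R=R\ker d$. So Lemma \ref{lem3.7}
gives $\ker\sigma_R\sim R\gr(\ker d)$. Invert $t_i$ and use Lemma
\ref{lem3.4}(b). We obtain
$R_{(i)}\otimes_S\ker\sigma=R_{(i)}\otimes_S\gr(\ker d)$ for every $i$.
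\end{proof}

\section{Vanishing of Integrals}

Throughout this section

\smallskip
\emph{let $U=U(\fg)$ be stably Ore.}
\smallskip

\noindent
Let $M$ be a finitely generated $U$-module. Fix a surjection
$d_0:F_0\to M$ from a finite filtered free module, and put
$\codim M=\codim\gr M$. By Lemmas \ref{lem3.6} and \ref{lem3.7}, for
every $c\geq1$ and the corresponding ring $R$,
\begin{equation}
\label{E4.0.1}
\codim M\geq c\iff\dim_L(R\otimes_UM)<\infty.
\tag{E4.0.1}
\end{equation}
In particular $\codim M$ does not depend on $d_0$.

By a \emph{finite complex over $M$} we mean a complex
$$F_c\xrightarrow{d_c}\cdots\to F_1\xrightarrow{d_1}F_0$$
of free modules with finite bases such that $d_0d_1=0$. An
\emph{enlargement} of it is a finite complex over $M$ obtained by adding
basis elements to $F_1,\dots,F_c$ and extending the differentials.

\begin{lemma}
\label{lem4.1}
Suppose $\codim M\geq c$. Every finite complex over $M$ has an
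enlargement $F$ such that $\HH^j(\Hom_U(F,U))=0$ for all $j<c$.
\end{lemma}

\begin{proof}
We enlarge and filter $F_1,\dots,F_c$ in turn. Write $G_j=\gr F_j$ and
$\sigma_j=\gr d_j$ for $j\geq1$. Put $G_0=\gr F_0$ and $\sigma_0=0$.
Suppose that $F_j$ has been constructed for some $j<c$, and that
$\ker\sigma_j/\gr(\ker d_j)$ is negligible. This holds for $j=0$, where
the quotient is $\gr M$.

Since $R$ is noetherian, $R\gr(\ker d_j)$ is generated by the symbols of
finitely many elements of $\ker d_j$. Add to $F_{j+1}$ basis elements
that map to these elements. Give every basis element of $F_{j+1}$, old
or new, the degree of its image, or degree $0$ if its image is zero.
Then $d_{j+1}$ is filtered and
$$\im\sigma_{j+1}\subset\gr(\im d_{j+1})\subset\gr(\ker d_j)
\subset\ker\sigma_j.$$
These four modules become equal after applying $R_{(i)}\otimes_S-$. So
$\HH_j(G)$ and $\gr(\im d_{j+1})/\im\sigma_{j+1}$ are negligible. By
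Proposition \ref{prop3.8}, $\ker\sigma_{j+1}/\gr(\ker d_{j+1})$ is
negligible, and the induction continues.

The matrices of the complex $G$ involve only finitely many variables. So
its homology modules are finitely generated over $S$. By Lemma
\ref{lem3.6}, $\Ext^a_S(\HH_b(G),S)=0$ whenever $a,b<c$. The spectral
sequence
$$\Ext^a_S(\HH_b(G),S)\ \Longrightarrow\ \HH^{a+b}(\Hom_S(G,S))$$
shows that $\Hom_S(G,S)$ is exact in degrees less than $c$.

The $F_j$ have finite rank. So $\Hom_U(F,U)$ has an exhaustive
filtration that is bounded below, with associated graded complex
$\Hom_S(G,S)$. Hence it too is exact in degrees less than $c$.
\end{proof}

\begin{proposition}
\label{prop4.2}
Suppose that $\fg$ has at most countable dimension, and let $P$ be a
free $U$-module. Then $\Ext^i_U(M,P)=0$ for all $i<\codim M$.
\end{proposition}

\begin{proof}
Let $c=i+1$. Using Lemma \ref{lem4.1} repeatedly, we construct
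successive enlargements $F^{(1)}\subset F^{(2)}\subset\cdots$, each of
which satisfies the conclusion of that lemma. For $j<c$ the kernel of
$d_j$ on $F^{(r)}_j$ has a countable basis. By a diagonal enumeration we
arrange that each element of each of these bases is made a boundary at
some later stage. The union $F^{(\infty)}$ is then the beginning, up to
degree $c$, of a free resolution of $M$.

The complex $C^{(r)}=\Hom_U(F^{(r)},P)$ is a direct sum of copies of
$\Hom_U(F^{(r)},U)$. So it is exact in degrees less than $c$. The
restriction maps $C^{(r+1)}\to C^{(r)}$ are surjective, and the inverse
limit is $\Hom_U(F^{(\infty)},P)$. The assertion now follows from the
Milnor exact sequence \cite[Theorem 3.5.8]{We}
\[0\to{\varprojlim}^1\,\HH^{i-1}(C^{(r)})\to\Ext^i_U(M,P)\to
\varprojlim\HH^i(C^{(r)})\to0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.4}]
Let $\fg$ be infinite dimensional. We claim that $\Ext^i_U(k,P)=0$ for
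all $i$ and all free modules $P$. If the dimension of $\fg$ is
countable, this is Proposition \ref{prop4.2}, because $\codim k=\infty$.

In general, $k$ is the direct limit of the modules $U\otimes_{U(\fh)}k$,
where $\fh$ runs over the subalgebras of countably infinite dimension.
Since $U$ is free over each $U(\fh)$, this gives a spectral sequence
$${\varprojlim_{\fh}}^a\,\Ext^b_{U(\fh)}(k,P)\ \Longrightarrow\
\Ext^{a+b}_U(k,P).$$
The module $P$ is free over each $U(\fh)$. So the left side vanishes by
Lemma \ref{lem3.1}(c) and the countable case. This proves the claim.

Taking $P=U$ shows that (INT) fails. Suppose that $k$ had finite
projective dimension $d$. Then $\Ext^d_U(k,-)$ would be a nonzero right
exact functor, and so it would be nonzero on some free module. Hence
(GLD) fails as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.5}]
If $\fg$ is finite dimensional, then $U$ is AS-Gorenstein
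\cite[Section 3.2]{Br}. The converse is Proposition \ref{prop2.4} in
positive characteristic, and it follows from Theorem \ref{thm0.4} in the
stably Ore case.
\end{proof}

The \emph{grade} $j(M)$ is the least $i$ with $\Ext^i_U(M,U)\neq0$, or
$\infty$ if there is no such $i$. Part (a) below is a form of the
Cohen-Macaulay property that makes sense in infinite dimension. Part (b)
is the Auslander condition.

\begin{theorem}
\label{thm4.3}
Suppose that $U$ is noetherian and stably Ore. Let $M$ be a finitely
generated $U$-module.
\begin{enumerate}
\item[(a)] $j(M)=\codim M$.
\item[(b)] $j(M')\geq c$ for every $c$ and every submodule
$M'\subset\Ext^c_U(M,U)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $c\geq1$ and the corresponding ring $R$, which has global dimension
$c$. We first recall that $\Ext^c_R(X,R)$ is finite dimensional over $L$
for every finitely generated $R$-module $X$. By passing to an associated
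graded module we may assume that $X$ is graded. Let $X'$ be its largest
graded submodule of finite length. The Koszul complex shows that
$\Tor^R_c(L,X/X')=0$, so $X/X'$ has projective dimension less than $c$.
Hence $\Ext^c_R(X,R)$ embeds in $\Ext^c_R(X',R)$, which is finite
dimensional.

Since $R$ is flat over $U$ on both sides,
\begin{equation}
\label{E4.3.1}
\Ext^i_U(M,U)\otimes_UR\cong\Ext^i_R(R\otimes_UM,R).
\tag{E4.3.1}
\end{equation}

(a) By Lemma \ref{lem2.1}(a), $\fg$ has at most countable dimension. So
Proposition \ref{prop4.2} gives $j(M)\geq\codim M$. Conversely, suppose
$j(M)\geq c$ and let $X=R\otimes_UM$. By \eqref{E4.3.1},
$\Ext^i_R(X,R)=0$ for $i\neq c$. Therefore
$X\cong\Ext^c_{R^{\sf op}}(\Ext^c_R(X,R),R)$ is finite dimensional over
$L$. By \eqref{E4.0.1}, $\codim M\geq c$.

(b) There is nothing to prove for $c=0$. For $c\geq1$, flatness and
\eqref{E4.3.1} show that $M'\otimes_UR$ is finite dimensional over $L$.
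The right module versions of \eqref{E4.0.1} and of (a) have the same
proofs, and they give $j(M')\geq c$.
\end{proof}

\section{Examples and Questions}

The first example shows that equality can hold in Theorem \ref{thm0.2}.

\begin{example}
\label{ex5.1}
Let $\operatorname{char}k=2$ and let $\fg$ have a basis $x,y$ with
$[x,y]=y$. Then $\HH_3(\fg,k)=0$. The cycles in $\fg\otimes\fg$ are
spanned by $x\otimes x$, $y\otimes y$ and $x\otimes y+y\otimes x$. The
boundaries are spanned by the last of these. Thus
$\dim\HH_1(\fg,\fg)=2=\dim\fg$.
\end{example}

The hypothesis in Theorem \ref{thm0.4} cannot be omitted, and the
theorem has no literal analog for groups.

\begin{example}
\label{ex5.2}
(a) Let $\fg$ be generated by $x_1,\dots,x_4$ subject to the relation
$[x_1,x_2]+[x_3,x_4]=0$. By \cite{Zh}, $U(\fg)$ has global dimension $2$
and is AS-Gorenstein in the sense used here, but it is not noetherian.
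So it has a homological integral although $\fg$ is infinite dimensional.

(b) The group $G=\langle a,b\mid bab^{-1}=a^2\rangle$ is solvable, hence
amenable, and it has a finite two-dimensional classifying space. So $kG$
satisfies the analogs of (GLD) and (INT). However, $G$ contains
$\mathbb Z[1/2]$, and so $kG$ is not noetherian.
\end{example}

We end with the two statements that our arguments lack. By Theorem
\ref{thm2.2}, a positive answer to the first would prove the
Sierra-Walton conjecture in characteristic $p$. For $p=3$ it concerns
the single module $S^2\fg$.

\begin{question}
\label{que5.3}
Suppose that $\operatorname{char}k=p>2$ and that $U(\fg)$ is noetherian.
Is $S^j\fg$ a finitely generated module for every $j<p$?
\end{question}

A positive answer to the second would remove the extra hypothesis from
Theorems \ref{thm0.5} and \ref{thm4.3}. For comparison, a group whose
group algebra is an Ore domain is amenable, by a theorem of Bartholdi
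and Kielak \cite{Ba}.

\begin{question}
\label{que5.4}
Is every noetherian enveloping algebra stably Ore?
\end{question}

\begin{thebibliography}{FHJLT}

\bibitem[AS]{AS} R.K. Amayo and I. Stewart,
\emph{Infinite-dimensional Lie algebras}, Noordhoff, Leyden, 1974.

\bibitem[AM]{AM} N. Andruskiewitsch and O. Mathieu,
\emph{Noetherian enveloping algebras of simple graded Lie algebras},
J. Math. Soc. Japan (2025).

\bibitem[Ba]{Ba} L. Bartholdi, \emph{Amenability of groups is
characterized by Myhill's theorem}, with an appendix by D. Kielak,
J. Eur. Math. Soc. \textbf{21} (2019), 3191--3197.

\bibitem[Br]{Br} K.A. Brown, \emph{Report on AS-Gorenstein Hopf
algebras}, preprint (2026), arXiv:2605.00774.

\bibitem[BG]{BG} K.A. Brown and K.R. Goodearl, \emph{Homological aspects
of Noetherian PI Hopf algebras and irreducible modules of maximal
dimension}, J. Algebra \textbf{198} (1997), 240--265.

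\bibitem[Bu]{Bu} L. Buzaglo, \emph{Enveloping algebras of
Krichever-Novikov algebras are not noetherian}, Algebr. Represent.
Theory \textbf{26} (2023).

\bibitem[Ca]{Ca} H. Cartan, \emph{La transgression dans un groupe de Lie
et dans un espace fibr\'e principal}, Colloque de topologie (espaces
fibr\'es), Bruxelles, 1950, 57--71.

\bibitem[Co]{Co} P.M. Cohn, \emph{On the embedding of rings in skew
fields}, Proc. London Math. Soc. (3) \textbf{11} (1961), 511--530.

\bibitem[De]{De} D. Degrijse, \emph{Amenable groups of finite
cohomological dimension and the zero divisor conjecture}, preprint
(2016).

\bibitem[El]{El} G. Elek, \emph{The amenability of affine algebras},
J. Algebra \textbf{264} (2003), 469--478.

\bibitem[FHJLT]{FHJLT} Y. F\'elix, S. Halperin, C. Jacobsson,
C. L\"ofwall and J.-C. Thomas, \emph{The radical of the homotopy Lie
algebra}, Amer. J. Math. \textbf{110} (1988), 301--322.

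\bibitem[FHT]{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas,
\emph{Exponential growth of Lie algebras of finite global dimension},
Proc. Amer. Math. Soc. \textbf{135} (2007), arXiv:math/0509546.

\bibitem[Ko]{Ko} J.-L. Koszul, \emph{Homologie et cohomologie des
alg\`ebres de Lie}, Bull. Soc. Math. France \textbf{78} (1950), 65--127.

\bibitem[LWZ]{LWZ} D.-M. Lu, Q.-S. Wu and J.J. Zhang, \emph{Homological
integral of Hopf algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007),
4945--4975.

\bibitem[Ma]{Ma} O. Mathieu, \emph{Weakly Noetherian Lie algebras and
the Sierra-Walton conjecture}, preprint (2026), arXiv:2605.18116.

\bibitem[Mo]{Mo} S. Montgomery, \emph{Hopf algebras and their actions on
rings}, CBMS Regional Conf. Ser. in Math. \textbf{82}, Amer. Math. Soc.,
1993.

\bibitem[SW]{SW} S.J. Sierra and C. Walton, \emph{The universal
enveloping algebra of the Witt algebra is not noetherian}, Adv. Math.
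\textbf{262} (2014), 239--260.

\bibitem[Sm]{Sm} M.K. Smith, \emph{Universal enveloping algebras with
subexponential but not polynomially bounded growth}, Proc. Amer. Math.
Soc. \textbf{60} (1976), 22--24.

\bibitem[ST]{ST} J. Summerfield and L. Topley, \emph{The Noetherian
property for enveloping algebras in positive characteristic}, preprint
(2026), arXiv:2612.05244.

\bibitem[We]{We} C.A. Weibel, \emph{An introduction to homological
algebra}, Cambridge University Press, 1994.

\bibitem[WZ]{WZ} Q.-S. Wu and J.J. Zhang, \emph{Noetherian PI Hopf
algebras are Gorenstein}, Trans. Amer. Math. Soc. \textbf{355} (2003),
1043--1066.

\bibitem[Zh]{Zh} J.J. Zhang, \emph{Non-noetherian regular rings of
dimension $2$}, Proc. Amer. Math. Soc. \textbf{126} (1998), 1645--1653.

\end{thebibliography}

\end{document}
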